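\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remarks}

\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Rigid Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the moduli space of smooth pointed complex curves with a given Weierstrass semigroup can have reduced isolated points, and that it can have arbitrarily many of them. More generally, for every $d\ge0$ these spaces have generically smooth components of dimension $d$ for infinitely many values of the genus. So the genus gives no lower bound tending to infinity for the dimension of a component. The examples are cyclic covers of the Fermat quartic, branched on torsion divisors that are arranged along a graph of large girth.

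\noindent 2020 Mathematics Subject Classification: 14H55, 14H10, 14H30.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth curve of genus $g$ and let $p\in C$. The pole orders of the functions regular on $C\setminus\{p\}$ form a numerical semigroup with $g$ gaps, the Weierstrass semigroup of $p$. The pointed curves with a given semigroup $H$ form a locally closed substack $\M^H_{g,1}$ of $\M_{g,1}$.

The dimension of $\M^H_{g,1}$ has been computed by Rim and Vitulli \cite{rv} for negatively graded semigroups, using the work of Pinkham \cite{pinkham}. Eisenbud and Harris \cite{eh} found components whose codimension equals the weight of $H$, for primitive semigroups of small weight. Pflueger \cite{pf} proved that the codimension of every component is at most the effective weight of $H$. This bound is empty when the effective weight is at least $3g-2$, and it leaves open the problem of how small a component can be. In \cite{pf} the value $2g$ is tentatively proposed as a bound for the codimension. The extreme form of the problem is whether a Weierstrass point can be \emph{rigid}, namely whether $\M^H_{g,1}$ can have an isolated point when $g\ge2$. This is the analogue for semigroups of the problem of rigid curves in projective space (cf.\ \cite[Ch.~1]{hm}).

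Here we show that it can, and that every other dimension occurs as well in arbitrarily large genus.

\begin{thm}\label{main}
Let $d\ge 0$ be an integer. Then for infinitely many $g$ there is a numerical semigroup $H$ with $g$ gaps such that $\M^H_{g,1}$ is smooth of dimension $d$ at some point.

Moreover, for $d=0$ one can choose $H$ so that the number of reduced isolated points of $\M^H_{g,1}$ exceeds any given bound.
\end{thm}

In our examples $p$ is a point of total ramification of a cyclic cover $C\to B$. Semigroups of such points, and their relation with torsion classes on $B$, have been studied by Cotterill, Pflueger and Zhang \cite{cpz} for $B$ hyperelliptic. The main point of our proof is that every first order deformation of $(C,p)$ which preserves the semigroup also preserves the Galois action. The use of abelian covers all of whose deformations are Galois is well known in dimension $\ge2$ (see \cite{pardini}, \cite{fp}, \cite{vakil}), where it rests on vanishing theorems. For curves the relevant cohomology groups do not vanish. We use instead a counting argument on a graph of large girth, in the spirit of Tanner's codes \cite{tanner}.

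\medskip
\noindent{\bf Notation and conventions.} The ground field is $\C$, and curves are smooth, connected and projective. The fractional part of $x\in\R$ is $\fr x\in[0,1)$. We give $\M^H_{g,1}$ its determinantal structure. Thus a family $f\colon\mathcal C\to T$ with a section $P$ belongs to $\M^H_{g,1}$ if and only if, for every $\nu\ge0$, the sheaf $R^1f_*\OO(\nu P)$ is locally free of rank equal to the number of gaps of $H$ greater than $\nu$.

\section{Quadratic differentials and cyclic covers}

This section reduces the study of the tangent space to $\M^H_{g,1}$ at a cyclic cover to a combinatorial problem (Proposition \ref{crit}).

For a pointed curve $(C,p)$ of genus $g\ge2$ we set $V:=H^0(2K_C+p)$. This is the cotangent space to $\M_{g,1}$ at $(C,p)$. We let $W\subset V$ be the span of the products
$$\omega\,df,\qquad f\in H^0(\OO_C(\nu p)),\quad \omega\in H^0(K_C-\nu p),\quad \nu\ge0 .$$
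The following fact is standard (cf.\ \cite{diaz}).

\begin{lem}\label{tangent}
If $H$ is the Weierstrass semigroup of $p$, then the tangent space to $\M^H_{g,1}$ at $(C,p)$ is contained in $W^\perp\subset V^*$.
\end{lem}
\begin{proof}
A first order deformation $\xi$ of $(C,p)$ is obtained by gluing the trivial deformations of $C\setminus\{p\}$ and of a disc around $p$ by means of a vector field $\partial$ on the punctured disc. Suppose that $\xi$ is tangent to $\M^H_{g,1}$. Then every $f\in H^0(\OO_C(\nu p))$ lifts to the deformation. So there is $f_1$, regular on $C\setminus\{p\}$, such that $f_1+\partial f$ has a pole of order $\le\nu$ at $p$. For $\omega\in H^0(K_C-\nu p)$ the residue theorem gives
$$\xi(\omega\,df)=\Res_p(\partial f)\,\omega=-\Res_pf_1\omega=0.\qedhere$$
\end{proof}

From now on $B\subset\pp^2$ is the Fermat quartic $x^4+y^4+z^4=0$. It has genus $3$, and it meets the coordinate lines in $12$ points, which are hyperflexes. We fix one of them and call it $b$.

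Let $\pi\colon C\to B$ be a cyclic cover of degree $m$ with group $G$. Assume that it is totally ramified over $b$, and let $p$ be the point over $b$. We denote by $Q\subset B\setminus\{b\}$ the set of the other branch points, and by $e_q$ the ramification index over $q\in B$. Let $\Gamma$ be the character group of $G$, written additively. An eigenvector of $G$ with character $k$ is said to have \emph{weight} $k$.

If $f\ne0$ is a rational function on $C$ of weight $k$ and $q\in B$, we set $\ord_qf:=(\ord_xf)/e_q$, where $x$ is any point over $q$. Then
\begin{equation}\label{degzero}
\sum_{q\in B}\ord_qf=0 .
\end{equation}
The number $v_q(k):=\fr{\ord_qf}$ depends only on $k$, and we define
$$\delta(k):=\sum_{q\in Q}v_q(k).$$
We have $\pi_*\OO_C=\bigoplus_{k\in\Gamma}L_k^{-1}$, where $L_k^{-1}$ is the sheaf of regular functions of weight $k$, and $\deg L_k=\delta(k)+v_b(k)$. Dually, $\pi_*K_C=\bigoplus_kK_B\otimes L_k$ (cf.\ \cite{pardini}).

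\begin{prop}\label{crit}
Assume that $\delta(k)\ge13$ for every $k\neq0$, and that $G$ acts non-trivially on $W^\perp$. Then there exist $\psi\in\Gamma\setminus\{0\}$, a non-zero vector $(\xi_q)\in\C^Q$, and vectors $\gamma(k)=(\gamma_q(k))\in\C^Q$ for $k\in\Gamma$, such that:
\begin{itemize}
\item[i)] $\xi_q=0$ if $v_q(\psi)=1-1/e_q$;
\item[ii)] $\gamma_q(k)=\xi_q\,v_q(k)$ if $v_q(k)+v_q(\psi)<1$;
\item[iii)] a linear combination of $r$ of the vectors $\gamma(k)$ that has fewer than $\delta(\psi)-6r$ non-zero entries is zero.
\end{itemize}
\end{prop}

\begin{proof}
Let $\xi\in W^\perp$ be an eigenvector of $G$ that is not invariant. Set $R:=\sum_{x\ne p}(e_{\pi(x)}-1)x$. Since $K_C+p=\pi^*(K_B+b)+R$, the subspace of $V$ of the sections vanishing on $R$ is
$$V'=\bigoplus_{k}H^0(B,2K_B+b+L_k).$$

We show first that $\xi$ vanishes on $V'$. It vanishes on the summand with $k=0$, because it is not invariant. The curve $B\setminus\{b\}$ is a smooth affine plane curve, with coordinates $X,Y$ that have poles of order $3$ and $4$ at $b$. So $dX\in H^0(K_B+4b)$ and $dY\in H^0(K_B+5b)$ have no common zero. They give an exact sequence
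$$0\to L_k(-8b)\to (K_B\otimes L_k)(-3b)\oplus (K_B\otimes L_k)(-4b)\to (K_B^{2}\otimes L_k)(b)\to0 .$$
For $k\ne0$ we have $\deg L_k(-8b)\ge5$, hence the last map is surjective on global sections. So the summands of $V'$ with $k\ne0$ are contained in $W$, and $\xi$ vanishes on them too.

It follows that there are germs of meromorphic vector fields $\partial_x$ at the points $x$ of $R$, with poles bounded by $R$, such that
$$\xi(\alpha)=\sum_x\Res_x(\partial_x\cdot\alpha)\qquad\text{for all }\alpha\in V.$$
Only the polar parts of the $\partial_x$ matter. After projecting to an eigenspace of $G$, we may assume that the collection $(\partial_x)$ has a weight $\psi$, and $\psi\ne0$.

For $q\in Q$ we choose a point $x$ over $q$. We also choose local coordinates $t$ at $x$ and $u$ at $q$ with $u=t^e$, where $e=e_q$. Write $w=v_q(\psi)$. The fields $t^j\partial/\partial u$, $0\le j\le e-2$, are a basis of the space of polar parts that we allow at $x$, and the stabilizer of $x$ acts on them by distinct characters. The field $t^{e-1}\partial/\partial u$ is regular. Hence we can take
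$$\partial_x=\xi_q\,t^{ew}\,\partial/\partial u,$$
with $\xi_q\in\C$ and with $\xi_q=0$ if $ew=e-1$. This gives i). The $\xi_q$ are not all zero, since $\xi\ne0$.

Now fix $k\in\Gamma$. Twisting $L_k^{-1}$ by a multiple of $b$ we obtain a line bundle of degree $6$, which has no base points. A general section of it is a function $f_k$ of weight $k$, regular on $C\setminus\{p\}$. It satisfies $\ord_qf_k=v_q(k)$ for every $q\in Q$, and its remaining zeros are the pull-back of a divisor $Z_k$ of degree $6$ disjoint from $Q\cup\{b\}$. Let $\nu$ be the order of the pole of $f_k$ at $p$. For every $\omega\in H^0(K_C-\nu p)$ we have
$$\sum_x\Res_x(\partial_xf_k)\,\omega=\xi(\omega\,df_k)=0.$$
By Serre duality there is a rational function $f_k^*$ that has the same polar part as $\partial_xf_k$ at each point $x$ of $R$, a pole of order $\le\nu$ at $p$, and no other poles. We may take $f_k^*$ of weight $k+\psi$. Then $h_k:=f_k^*/f_k$ has weight $\psi$ and is regular at $p$. Away from $R$ its poles are bounded by $\pi^*Z_k$.

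At the point $x$ chosen over $q\in Q$ we write
$$h_k=\frac{\partial_xf_k}{f_k}+\frac{f_k^*-\partial_xf_k}{f_k}.$$
The first term is $\xi_qv_q(k)t^{ew-e}+O(t^{ew})$. The second term has order $\ge-ev_q(k)$ in $t$, and it involves only exponents congruent to $ew$ modulo $e$. So it is always $O(t^{ew-e})$, and it is $O(t^{ew})$ if $v_q(k)+w<1$. Therefore
$$h_k=\gamma_q(k)\,t^{ew-e}+O(t^{ew})$$
for numbers $\gamma_q(k)$ that satisfy ii).

Finally, consider a linear combination of $r$ of the $\gamma(k)$ with $N$ non-zero entries, and let $h$ be the same combination of the $h_k$. We have $\ord_qh\ge v_q(\psi)-1$ at $N$ points of $Q$, and $\ord_qh\ge v_q(\psi)$ at the others. Outside $Q$ the orders of $h$ add up to at least $-6r$. If $h\ne0$, then \eqref{degzero} gives $\delta(\psi)-N-6r\le0$. This proves iii).
\end{proof}

\section{The construction}

Fix $d\ge0$ and set
$$\kappa:=d+6,\qquad n:=50\kappa,\qquad N_0:=3(2\kappa n^2+6).$$
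We construct the cover in three stages: we choose a graph, then the branch divisors, then the equations.

\begin{lem}\label{graph}
There is a finite bipartite graph with vertex classes $I$ and $S$ such that:
\begin{itemize}
\item[i)] each $i\in I$ has $n$ neighbours and each $s\in S$ has $2n$ neighbours;
\item[ii)] every cycle has length greater than $2N_0$;
\item[iii)] $I$ is a disjoint union of pairs $\{i(s),i'(s)\}$, $s\in S$, where $i(s)$ and $i'(s)$ are neighbours of $s$.
\end{itemize}
\end{lem}
\begin{proof}
The complete bipartite graph with $|I|=2n$ and $|S|=n$ satisfies i) and iii), and so does every finite covering of it. Its fundamental group is free, hence residually finite. So there is a normal subgroup of finite index that contains none of the finitely many conjugacy classes of non-trivial cyclically reduced loops of length $\le2N_0$. The corresponding covering satisfies ii).
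\end{proof}

We write $S_i\subset S$ for the set of neighbours of $i\in I$, and $I_s\subset I$ for the set of neighbours of $s\in S$. By ii), $|S_i\cap S_j|\le1$ for $i\ne j$.

We say that a divisor $D$ on $B$ has \emph{order} $\tau$ if the class of $D-(\deg D)b$ has order $\tau$ in the Jacobian $J$ of $B$. Each of the $11$ hyperflexes different from $b$ has order dividing $4$. We single out $12$ elements $s_0,\dots,s_{11}$ of $S$ and call them \emph{special}. For each $s\in S$ we choose two reduced effective divisors $D_s$ and $D'_s$, which we call \emph{blocks}, so that:
\begin{itemize}
\item[a)] the blocks are pairwise disjoint and do not contain $b$;
\item[b)] $D'_{s_1},\dots,D'_{s_{11}}$ are the hyperflexes different from $b$, the block $D_{s_0}$ has degree $d+3$, and all the other blocks have degree $3$;
\item[c)] $h^0(K_B-D)=0$ for every block $D$ of degree $\ge3$;
\item[d)] the order of $D_s$ is a power of $3$ and the order of $D'_s$ is a power of $2$.
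\end{itemize}
The blocks of degree $\ge3$ can be chosen one at a time. Indeed, the reduced divisors of a given degree $\ge3$ that satisfy c) and avoid a given finite set cover a dense open subset of $J$, and the points of order a power of a given prime are Zariski dense in $J$.

We let $Q_s$ be the support of $D_s+D'_s$, so that $|Q_s|\le\kappa$, and we set $Q:=\bigcup_sQ_s$.

\begin{lem}\label{equations}
There are arbitrarily large distinct primes $\ell_i$ $(i\in I)$, integers $a_{is}$ prime to $\ell_i$ $(s\in S_i)$, and rational functions $F_i$ on $B$ with
\begin{equation}\label{divF}
\dv F_i=\ell_i\sum_{s\in S_i}\Big(\Big\langle\frac{2a_{is}}{\ell_i}\Big\rangle D_s+\Big\langle\frac{-3a_{is}}{\ell_i}\Big\rangle D'_s\Big)-\nu_i\,b,
\end{equation}
such that:
\begin{itemize}
\item[i)] $\ell_j<\ell_i\ell_{i'}$ for all $i,i',j\in I$;
\item[ii)] $\ell_i$ does not divide $\nu_i$;
\item[iii)] for every block $D$, the divisor $D-(\deg D)b$ is a $\Q$-linear combination of the divisors $\dv F_i$.
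\end{itemize}
\end{lem}
\begin{proof}
Given real numbers $\theta_{is}\notin\frac16\Z$, we form a square matrix whose rows are indexed by $I$ and whose columns are indexed by the blocks. In the row $i$ and the columns $D_s,D'_s$ we put the pair $(\fr{2\theta_{is}},\fr{-3\theta_{is}})$ if $s\in S_i$, and the pair $(0,0)$ otherwise.

Let us allow for a moment the pairs with $s\in S_i$ to be arbitrary in $\R^2$. The determinant is an affine function of each pair. It is not identically zero, because by Lemma \ref{graph}, iii) one can obtain a permutation matrix. The points $(\fr{2\theta},\fr{-3\theta})$ with $\theta\notin\frac16\Z$ do not lie on a line. So, replacing the pairs one at a time, we find $\theta_{is}$ for which the determinant is non-zero. After a small perturbation we also have, for every $i$,
$$\sum_{s\in S_i}\big(\fr{2\theta_{is}}\deg D_s+\fr{-3\theta_{is}}\deg D'_s\big)\notin\Z,$$
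since this sum has derivative $-3$ with respect to $\theta_{is}$ when $s$ is not special. Both conditions are open.

Let $\tau$ be a power of $3$ divisible by the orders of all the $D_s$, and let $\tau'$ be a power of $2$ divisible by the orders of all the $D'_s$. For $L$ large, choose distinct primes $\ell_i$ between $L$ and $L^2$. They satisfy i). By the Chinese remainder theorem there are integers $a_{is}$ with $|a_{is}-\ell_i\theta_{is}|\le\tau\tau'$ and
$$2a_{is}\equiv\ell_i\lfloor2\theta_{is}\rfloor\pmod\tau,\qquad -3a_{is}\equiv\ell_i\lfloor-3\theta_{is}\rfloor\pmod{\tau'}.$$
If $L$ is large enough, then $a_{is}/\ell_i$ is so close to $\theta_{is}$ that the integral parts above and the two open conditions are unchanged, and $a_{is}$ is prime to $\ell_i$. The coefficients of $D_s$ and $D'_s$ in \eqref{divF} are then divisible by $\tau$ and $\tau'$ respectively, so the functions $F_i$ exist. The two open conditions give iii) and ii).
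\end{proof}

We take $\ell_i>12$ for all $i$, and we let $\pi\colon C\to B$ be the cover with function field
$$\C(C)=\C(B)(y_i: i\in I),\qquad y_i^{\ell_i}=F_i .$$
Since the $\ell_i$ are distinct primes and $\ell_i\nmid\nu_i$, the cover is cyclic of degree $m=\prod\ell_i$ and it is totally ramified over $b$. Its other branch points are the points of $Q$, and $e_q=\prod_{i\in I_s}\ell_i$ for $q\in Q_s$.

We identify $\Gamma$ with $\bigoplus_i\Z/\ell_i$, so that $\prod y_i^{k_i}$ has weight $k=(k_i)$. The \emph{support} of $k$ is $\{i:k_i\ne0\}$. We set
$$\theta_s(k):=\sum_{i\in I_s}\frac{k_ia_{is}}{\ell_i}\in\Q/\Z .$$
Then $\theta_s(k)\ne0$ if and only if $I_s$ meets the support of $k$. Moreover
$$v_q(k)=\fr{2\theta_s(k)}\ \text{ for }q\in D_s,\qquad v_q(k)=\fr{-3\theta_s(k)}\ \text{ for }q\in D'_s .$$
In particular, let $q\in Q_s$, let $T\subset I_s$ be non-empty and set $\ell_T=\prod_{i\in T}\ell_i$. Then there is a $k$ with support $T$ and $v_q(k)=1/\ell_T$.

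The contribution $\delta_s(k):=\sum_{q\in Q_s}v_q(k)$ of $s$ to $\delta(k)$ is controlled by the periodic function
$$\sigma(\theta):=\fr{2\theta}+\fr{-3\theta}=
\begin{cases}
1-\theta&\text{on }(0,\frac13)\cup(\frac12,\frac23),\\[2pt]
2-\theta&\text{on }(\frac13,\frac12)\cup(\frac23,1).
\end{cases}$$
Namely, we have
\begin{equation}\label{local}
\begin{gathered}
0\le\delta_s(k)<\kappa,\qquad \delta_s(k)\ge\tfrac13\ \text{ if }\theta_s(k)\ne0,\\
\delta_s(k)=3\sigma(\theta_s(k))\ \text{ if $s$ is not special.}
\end{gathered}
\end{equation}
The exponents $2$ and $-3$ were chosen for the sake of the following property.

\begin{lem}\label{sigma}
Let $0<\varphi<1$. Then $\sigma(\theta+\varphi)-\sigma(\theta)\ge\frac16$ for all $\theta$ in an open interval of length at least $\min(\varphi,1-\varphi,\frac1{12})$.
\end{lem}
\begin{proof}
If $\varphi\le\frac5{12}$, take the $\theta\in(0,\frac13)$ with $\theta+\varphi\in(\frac13,\frac12)$. If $\frac5{12}\le\varphi\le\frac56$, take the $\theta\in(0,\frac13)$ with $\theta+\varphi\in(\frac23,1)$. In both cases the difference is $1-\varphi$. If $\varphi\ge\frac56$, take $\theta\in(\frac12,\frac32-\varphi)$. Then $\theta+\varphi-1\in(\frac13,\frac12)$, and the difference is $2-\varphi$.
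\end{proof}

\section{The main result}

In this section $(C,p)$ is the pointed curve just constructed. We deal separately with the invariant and the non-invariant part of $V/W$.

\begin{prop}\label{invariant}
The subspace $W\cap V^G$ has codimension at most $d$ in $V^G$.
\end{prop}
\begin{proof}
Pull-back identifies $V^G$ with $H^0(B,2K_B+Q+b)$. Let $W_0$ be the subspace corresponding to $W\cap V^G$.

Let $\eta\in H^0(K_B)$. The function $y_i$ vanishes only over the points $q\in Q$, to order at most $e_q-1$. Hence $\omega=\pi^*\eta/y_i$ is holomorphic, and its order at $p$ is at least the order of the pole of $y_i$. So $W$ contains $\omega\,dy_i$, and $W_0$ contains $\eta\,dF_i/F_i$.

For a block $D$ set $\rho_D:=\frac1N\,dF/F$, where $F$ is any function with divisor $N(D-(\deg D)b)$, $N>0$. This form has residue $1$ at each point of $D$, and it is regular outside $D$ and $b$. By Lemma \ref{equations}, iii) it is a linear combination of the forms $dF_i/F_i$. Therefore
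\begin{equation}\label{inW}
H^0(K_B)\cdot\rho_D\subset W_0\qquad\text{for every block }D.
\end{equation}

We claim that $W_0$ contains $H^0(2K_B+b)$. Put $\rho_b:=0$, so that \eqref{inW} holds for all $12$ hyperflexes. We work in the affine chart $z=1$, where $\Omega=dx/y^3$, $x\Omega$, $y\Omega$ are a basis of $H^0(K_B)$. Let $q=(\zeta,0)$ and $q'=(\zeta',0)$ be two distinct hyperflexes on the line $y=0$, so that $\zeta^4=\zeta'^4=-1$. The function $(x-\zeta)/(x-\zeta')$ has divisor $4q-4q'$. Hence $y\Omega\,(\rho_q-\rho_{q'})$ is a non-zero multiple of
$$\frac{x^4+1}{(x-\zeta)(x-\zeta')}\,\Omega^2 .$$
As $\zeta,\zeta'$ vary, these elements span $\langle1,x,x^2\rangle\,\Omega^2$. In other words, if we identify $H^0(2K_B)$ with the space of quadratic forms, then $W_0$ contains all the forms in $x,z$. By symmetry it contains also those in $y,z$ and those in $x,y$, hence it contains $H^0(2K_B)$. Next take a hyperflex $q\neq b$ and an $\eta$ that vanishes at $q$ but not at $b$. Then $\eta\rho_q$ lies in $H^0(2K_B+b)$ and has a pole at $b$. This proves the claim.

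The quotient of $H^0(2K_B+Q+b)$ by $H^0(2K_B+b)$ is the space $\C^Q$ of the polar parts along $Q$. For a block $D$, the image of $H^0(K_B)\cdot\rho_D$ is a subspace of $\C^D$ of dimension $3-h^0(K_B-D)$. By b) and c) this dimension is $\deg D$ for $D\ne D_{s_0}$, and it is $\deg D-d$ for $D=D_{s_0}$. The statement now follows from \eqref{inW}.
\end{proof}

\begin{prop}\label{galois}
The group $G$ acts trivially on $W^\perp$.
\end{prop}
\begin{proof}
By \eqref{local} we have $\delta(k)\ge n/3\ge13$ for every $k\ne0$. Suppose that the statement fails, and let $\psi$, $\xi_q$, $\gamma(k)$ be given by Proposition \ref{crit}. We are going to show that all the $\xi_q$ vanish, which is a contradiction.

Let $P\subset I$ be the support of $\psi$, and set
$$c:=|P|\ge1,\qquad A:=\bigcup_{j\in P}S_j=\{s:\theta_s(\psi)\ne0\}.$$
By \eqref{local}, $\delta(\psi)\ge|A|/3$. We say that $q\in Q$ is \emph{bad} for $k$ if $v_q(k)+v_q(\psi)\ge1$. Thus $\gamma_q(k)=\xi_qv_q(k)$ unless $q$ is bad for $k$. We shall use repeatedly two consequences of this:
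\begin{itemize}
\item if $\theta_s(k)=0$, then $\gamma_q(k)=0$ for $q\in Q_s$;
\item if $s\notin A$, then $\gamma_q(k)=\xi_qv_q(k)$ for $q\in Q_s$ and for every $k$.
\end{itemize}
\medskip

\noindent Step 1: {\it If $|A|>N_0$, then $\xi_q=0$ for every $q$.}
\smallskip

Let $q\in Q_s$. By Proposition \ref{crit}, i) we may assume that $v_q(\psi)\le1-2/e_q$. Choose $k$ with support $I_s$ and $v_q(k)=1/e_q$. Then $\theta_{s'}(k)\neq0$ for at most $2n^2$ elements $s'\in S$, so $\gamma(k)$ has at most $2\kappa n^2$ non-zero entries. Since $\delta(\psi)>N_0/3=2\kappa n^2+6$, Proposition \ref{crit}, iii) gives $\gamma(k)=0$. The point $q$ is not bad for $k$, hence $\xi_q=0$.
\medskip

From now on we assume that $|A|\le N_0$. Let $P'\supset P$ be the set of the $i\in I$ with $|S_i\cap A|\ge2$. We call $s\in A$ \emph{simple} if it has only one neighbour in $P'$. This neighbour then belongs to $P$.
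\medskip

\noindent Step 2: {\it We have $|A|\ge(n-1)c$ and $\delta(\psi)>16\kappa c$. At most $2c$ elements of $A$ are not simple.}
\smallskip

A cycle in the subgraph spanned by $A\cup P'$ would have length at most $2|A|\le2N_0$. So this subgraph is a forest, and so is the subgraph spanned by $A\cup P$. The latter has $nc$ edges, hence $nc<|A|+c$. This gives the first inequality. The second one follows, because $(n-1)/3>16\kappa$.

Let $E$ be the number of edges between $A$ and $P'$. We have $|A|\le nc$ and
$$nc+2(|P'|-c)\le E<|A|+|P'| .$$
Hence $|P'|<2c$. The number of elements of $A$ that are not simple is at most $E-|A|<|P'|$.
\medskip

In the next two steps we use that $|S_i\cap A|\le c$ for $i\notin P$. This holds because $S_i$ meets each $S_j$, $j\in P$, at most once.
\medskip

\noindent Step 3: {\it If $s\notin A$, then $\xi_q=0$ for $q\in Q_s$.}
\smallskip

Take distinct $i,i'\in I_s$. They do not belong to $P$, and $S_i\cap S_{i'}=\{s\}$. Choose $k$ with support $\{i\}$ and $k'$ with support $\{i'\}$ such that $v_q(k)+v_q(k')>1$, and consider
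$$\gamma:=\gamma(k)+\gamma(k')-\gamma(k+k').$$
The entries of $\gamma$ on $Q_{s'}$ vanish if $s'\notin S_i\cup S_{i'}$. If $s'\notin A$, then the entry at $q'\in Q_{s'}$ is
$$\xi_{q'}\big(v_{q'}(k)+v_{q'}(k')-v_{q'}(k+k')\big).$$
This is zero for $s'\ne s$, since one of $v_{q'}(k)$, $v_{q'}(k')$ then vanishes. It is equal to $\xi_q$ for $q'=q$.

So $\gamma$ has at most $\kappa(2c+1)$ non-zero entries. Since $\kappa(2c+1)+18\le6\kappa c<\delta(\psi)$, we get $\gamma=0$, and therefore $\xi_q=0$.
\medskip

\noindent Step 4: {\it If $s\in A$ is simple, then $\xi_q=0$ for $q\in Q_s$.}
\smallskip

Let $j$ be the only element of $I_s\cap P$, so that $v_q(\psi)\le1-1/\ell_j$. Take distinct $i,i'\in I_s\setminus\{j\}$, and choose $k$ with support $\{i,i'\}$ and $v_q(k)=1/(\ell_i\ell_{i'})$. By Lemma \ref{equations}, i) the point $q$ is not bad for $k$.

By Step 3, the entries of $\gamma(k)$ on $Q_{s'}$ vanish unless $s'\in A\cap(S_i\cup S_{i'})$. So there are at most $2\kappa c<\delta(\psi)-6$ non-zero entries. Hence $\gamma(k)=0$ and $\xi_q=0$.
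\medskip

\noindent Step 5: {\it If $s\in A$ is not simple, then $\xi_q=0$ for $q\in Q_s$.}
\smallskip

As in Step 1 we may assume that $v_q(\psi)\le1-2/e_q$. It is enough to find $k$ with $v_q(k)=1/e_q$ and $\gamma(k)=0$. The first condition prescribes the components $k_i$ for $i\in I_s$. We choose the remaining components so that few points are bad for $k$.

Call $s'\in A$ \emph{good} if it is simple and not special. By Step 2, at most $2c+12\le14c$ elements of $A$ are not good, and at least $(n-15)c$ are good.

Let $s'$ be good and let $j$ be its neighbour in $P$. Take distinct $i,i'\in I_{s'}\setminus\{j\}$. They do not belong to $P'$, so $s'$ is their only neighbour in $A$. Thus changing $k_i$ and $k_{i'}$ does not affect $\theta_{s''}(k)$ for any other $s''\in A$, and in particular it does not affect $v_q(k)$. On the other hand, it makes $\theta_{s'}(k)$ run through a coset of $\frac1{\ell_i\ell_{i'}}\Z$.

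The element $\varphi=\theta_{s'}(\psi)$ is a non-zero multiple of $1/\ell_j$. So the interval of Lemma \ref{sigma} has length at least $1/\ell_j>1/(\ell_i\ell_{i'})$, and it meets this coset. By \eqref{local} we can therefore choose $k_i$ and $k_{i'}$ so that
$$\delta_{s'}(k+\psi)-\delta_{s'}(k)\ge\tfrac12 .$$
We do this for every good $s'$, and we set the components of $k$ that have not yet been chosen equal to zero.

The difference $\delta_{s'}(k+\psi)-\delta_{s'}(k)$ is zero for $s'\notin A$, and it is always greater than $-\kappa$. Since $n=50\kappa$ and $\kappa\ge6$, we obtain
\begin{equation}\label{gain}
\delta(k+\psi)-\delta(k)\ge\tfrac12(n-15)c-14\kappa c>2\kappa c+6 .
\end{equation}

The number of points that are bad for $k$ is exactly $\delta(k)+\delta(\psi)-\delta(k+\psi)$. By Steps 2, 3 and 4, there are at most $2\kappa c$ points $q'$ with $\xi_{q'}\ne0$. At all the other points the entries of $\gamma(k)$ vanish. So by \eqref{gain} the vector $\gamma(k)$ has fewer than $\delta(\psi)-6$ non-zero entries, and $\gamma(k)=0$.
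\medskip

Steps 1, 3, 4 and 5 show that every $\xi_q$ vanishes, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be the genus of $C$ and let $H$ be the semigroup of $p$. By Lemma \ref{tangent} and Propositions \ref{invariant} and \ref{galois}, the tangent space to $\M^H_{g,1}$ at $(C,p)$ has dimension at most $d$.

Let $U\subset|D_{s_0}|\cong\pp^d$ be the open set of the reduced divisors that are disjoint from $b$ and from the other blocks. We let $D_{s_0}$ vary in $U$, keeping all the other data fixed. This gives a family of pointed curves of genus $g$.

The semigroup is constant in this family. Indeed, eigenfunctions of different weights have orders at $p$ that are distinct modulo $m$. So the semigroup is determined by the numbers $v_b(k)$ and $h^0(L_k^{-1}(jb))$. The numbers $v_b(k)$ do not change. The bundle $L_k^{-1}$ is associated with the divisor $\lfloor\sum_i(k_i/\ell_i)\dv F_i\rfloor$, which is an integral combination of $b$ and of the blocks with fixed coefficients, so it does not change either.

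The stabilizer of $p$ in $\Aut(C)$ is cyclic, hence $G$ is its only subgroup of order $m$. It follows that $(C,p)$ determines the cover $\pi$, and in particular its branch points with their indices, up to the finite group $\Aut(B)$. So the map from $U$ to the moduli space has finite fibres, and $\M^H_{g,1}$ has dimension at least $d$ at $(C,p)$. Therefore it is smooth of dimension $d$ at that point. Since $g>m$ and the primes $\ell_i$ can be taken arbitrarily large, we get infinitely many values of $g$.

Finally let $d=0$, and let $N$ be the number of reduced isolated points of $\M^H_{g,1}$. The conjugates of $(C,p)$ under the automorphisms of $\C$ are among these points. The set $Q_{s_0}$ has $6$ elements, and it consists of the points of $B$ with ramification index $\prod_{i\in I_{s_0}}\ell_i$. Since $B$ is defined over $\Q$, the previous paragraph shows that each point of $Q_{s_0}$ has at most $6N|\Aut(B)|$ conjugates.

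On the other hand, there are infinitely many choices for the torsion class of $D_{s_0}$. By Northcott's theorem $J$ has only finitely many torsion points of bounded degree over $\Q$. So we can choose $D_{s_0}$ to contain a point of arbitrarily large degree, and then $N$ is arbitrarily large.
\end{proof}

\begin{rem}
i) By \cite{pinkham}, $\M^H_{g,1}$ is the quotient by $\C^*$ of the locus of smooth fibres in the negatively weighted part of the versal deformation of the monomial curve $\operatorname{Spec}\C[H]$. So for $d=0$ this part has a smoothing component of dimension one, over which all the smooth fibres are isomorphic.

ii) The bound $2g$ for the codimension can be broken by much simpler examples, whose dimension is however only known to be small compared with $g$. The semigroup generated by $2^k$ and by the numbers $2^k+2^i$, $0\le i<k$, has $k2^{k-1}$ gaps. Its monomial curve is a complete intersection of $k$ binomials of degree at most $3\cdot2^k$. Counting the terms of lower degree that can be added to these binomials, one finds $\dim\M^H_{g,1}\le k\binom{k+3}2$.

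iii) Theorem \ref{main} is a statement about components. We have not shown that our spaces $\M^H_{g,1}$ have no other components, and we do not know whether $\M^H_{g,1}$ can be finite and non-empty for some $g\ge2$.

iv) Because of the condition on the girth, the genus of our examples is enormous. We have made no attempt to find the smallest genus in which a rigid Weierstrass point exists.
\end{rem}

\begin{thebibliography}{99}

\bibitem{cpz} E.~Cotterill, N.~Pflueger, N.~Zhang, \emph{Weierstrass semigroups from cyclic covers of hyperelliptic curves}, preprint (2022).

\bibitem{diaz} S.~Diaz, \emph{Tangent spaces in moduli via deformations with applications to Weierstrass points}, Duke Math. J. {\bf 51} (1984), 905--922.

\bibitem{eh} D.~Eisenbud, J.~Harris, \emph{Existence, decomposition, and limits of certain Weierstrass points}, Invent. Math. {\bf 87} (1987), 495--515.

\bibitem{fp} B.~Fantechi, R.~Pardini, \emph{Automorphisms and moduli spaces of varieties with ample canonical class via deformations of abelian covers}, Comm. Algebra {\bf 25} (1997), 1413--1441.

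\bibitem{hm} J.~Harris, I.~Morrison, \emph{Moduli of curves}, Graduate Texts in Math. {\bf 187}, Springer, 1998.

\bibitem{pardini} R.~Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math. {\bf 417} (1991), 191--213.

\bibitem{pf} N.~Pflueger, \emph{On nonprimitive Weierstrass points}, Algebra Number Theory {\bf 12} (2018), 1923--1947.

\bibitem{pinkham} H.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque {\bf 20} (1974).

\bibitem{rv} D.~S.~Rim, M.~A.~Vitulli, \emph{Weierstrass points and monomial curves}, J. Algebra {\bf 48} (1977), 454--476.

\bibitem{tanner} R.~M.~Tanner, \emph{A recursive approach to low complexity codes}, IEEE Trans. Inform. Theory {\bf 27} (1981), 533--547.

\bibitem{vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}
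\end{document}
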